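# Diffusion approximations without linear response

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a diffusion approximation for deterministic fast–slow recursions in which the slow variable feeds back into a piecewise expanding fast map. The classical formula for the limiting drift differentiates the statistics of the fast map with respect to the slow variable, and for piecewise expanding maps this derivative typically does not exist. We show that, under transversality and nondegeneracy conditions, the slow variable nevertheless converges to a diffusion whose drift is a distribution. In an explicit example the limit is not a semi-martingale. A second example shows that without transversality the approximation can fail, even when the statistics of the fast map depend smoothly on the slow variable. Linear response is therefore neither necessary nor sufficient for homogenization.

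## 1. Introduction

This article concerns the long-time behaviour of the recursion

$$x_{k+1}=x_k+\varepsilon b(x_k,y_k)+\varepsilon^2a(x_k,y_k),\qquad y_{k+1}=T_{x_k}(y_k).\tag{1.1}$$

Here $x_k\in\mathbb R^d$ is slow, and each $T_x$ is a chaotic map with invariant measure $\mu_x$. We write $\bar v(x)=\int v(x,y)\,\mu_x(dy)$, and $b=v-\bar v$ is the centred version of a given function $v$. The only randomness is in $y_0$. We want the limit of the path $X^\varepsilon(t)=x_{\lfloor t/\varepsilon^2\rfloor}$ as $\varepsilon\to0$.

A formal two-scale expansion predicts the Itô equation

$$dX=D(X)\,dt+\Sigma^{1/2}(X)\,dW.\tag{1.2}$$

With the notation $f^{(j)}(x,y)=f(x,T_x^jy)$, its coefficients are

$$\Sigma(x)=\int b\otimes b\,d\mu_x+\sum_{j\ge1}\int\big(b\otimes b^{(j)}+b^{(j)}\otimes b\big)\,d\mu_x,\tag{1.3}$$

$$D=\bar a+\sum_{j\ge0}D_j,\qquad D_j(x)=\frac d{dt}\Big|_{t=0}\int v^{(j)}\big(x+tb(x,y),T_xy\big)\,\mu_x(dy).\tag{1.4}$$

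Whether this prediction makes sense depends on how $T_x$ varies with $x$, as the following examples show.

**Example 1.1 (No feedback).** If $T_x=T$, the noise $T^ky_0$ is given in advance. Kelly [23] showed how a limit theorem for the noise and its iterated sums yields one for the recursion, and singled out fast–slow systems as a principal application. This rough path approach now covers large classes of nonuniformly hyperbolic systems [24, 25, 6]. Partially hyperbolic systems were treated earlier in [11]. With feedback there is no such given noise, and the approach does not apply directly.

**Example 1.2 (Smooth feedback).** When $T_x$ depends on $x$, the series (1.4) contains the derivative of the statistics of $T_x$ with respect to $x$. The existence of such derivatives is called *linear response*. It holds for smooth uniformly hyperbolic systems, and there the method of standard pairs gives diffusion limits and other limit theorems [12, 13, 9]. The method also handles a billiard model with a smooth invariant measure [5]. For an approach that adds noise to the fast variable, see [14]. All the limiting equations in these works are classical SDEs.

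**Example 1.3 (Piecewise expanding maps).** Let $T_x(y)=xy \bmod 1$, or let $T_x$ be another family of piecewise expanding interval maps. Averages under $\mu_x$ have modulus of continuity $t\log(1/t)$ [20], and this cannot be improved in general [2]. For unimodal maps, linear response holds when the family is tangent to a topological class [3]. When the family is transversal to these classes, nondegenerate averages are not Lipschitz on any set of positive measure [8]. Diffusion coefficients are similarly irregular [21]. Formula (1.4) then has no evident meaning.

**Example 1.4 (A lacunary drift).** The difficulty already appears in

$$x_{k+1}=x_k+\varepsilon\cos(\pi y_k),\qquad y_{k+1}=3y_k+x_k \bmod 1,\qquad y_k\in[0,1).\tag{1.5}$$

Here $D_j$ oscillates with frequency of order $3^j$, and its amplitude does not decay.

We prove that for transversal families (1.2) is still correct, provided (1.4) is read as a series of *distributions*. We know of no earlier diffusion approximation of this kind for a deterministic system. For (1.5) the limit is not a semi-martingale, so it differs from an Itô integral by more than a correction of finite variation. We also give a nontransversal family which has linear response but no diffusion limit. Thus transversality, which destroys linear response, is what makes the diffusion approximation work here.

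### 1.1. Diffusion approximations with a rough drift

The drift felt by (1.1) can be logarithmically large in $\varepsilon$, and it oscillates on every scale down to $\varepsilon$, the length of one step. The proof has three parts.

1. A local limit estimate shows that the slow variable forgets its position on scales below $\varepsilon$. Hence the drift may be replaced by its average over a slightly larger scale.
2. As $x$ varies, the jumps of the invariant density sweep out hypersurfaces. By transversality these are expanded by the dynamics and equidistribute. Hence the terms of (1.4) decay exponentially once they are integrated in $x$, and the averaged drift converges as a distribution.
3. An $\varepsilon$-dependent Zvonkin transformation removes the rough drift and reduces the problem to a classical diffusion approximation.

Several of the ingredients are borrowed. Standard pairs are due to Dolgopyat [11, 12], and were combined with local limit theorems in [9]. The cancellation argument in the first step is in the spirit of [10, 15]. Equidistribution in parameter space is the theme of [27, 8]. Canestrari [4] observed that singular response terms carried by unstable curves can equidistribute, for perturbations of a map with a smooth invariant density. The transformation in the last step goes back to [30], and was applied to distributional drifts in [17, 29].

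Section 2 states the results and Section 3 gives three applications. Section 4 treats the limiting equation and carries out the third step. Section 5 sets up standard pairs, and Sections 6 and 7 carry out the first two steps. Section 8 completes the proof of the main theorem.

## 2. The main results

Partition $[0,1)$ into intervals $I_1,\dots,I_q$, and let $\mathcal C$ be the set of integer translates of their endpoints. For each $i$, let $T_i:\mathbb R^d\times\mathbb R\to\mathbb R$ and $v_i,a_i:\mathbb R^d\times\mathbb R\to\mathbb R^d$ be smooth. We assume that $v_i$, $a_i$ and all derivatives of $T_i,v_i,a_i$ are bounded, and that

$$|\partial_yT_i|\ge\lambda>2 .$$

For $y\in I_i$, put $T_x(y)=T_i(x,y)\bmod1$, $v=v_i$ and $a=a_i$.

An *orbit* over $x$ is a sequence $(i_k,y_k)_{k\ge0}$ with $y_k\in\overline{I_{i_k}}$ and $y_{k+1}-T_{i_k}(x,y_k)\in\mathbb Z$. At an endpoint, either adjacent branch may be used. Along an orbit, set

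$$\Pi_n=\prod_{k<n}\partial_yT_{i_k}(x,y_k),\qquad J_n=\sum_{k<n}\frac{\nabla_xT_{i_k}(x,y_k)}{\Pi_{k+1}} .$$

Let $U\subset\mathbb R^d$ be a bounded domain with smooth boundary, and let $Q$ be a compact set with $\overline U\subset\operatorname{int}Q$. We make three assumptions on the frozen maps $T_x$, $x\in Q$.

**(A1) Mixing.** Each $T_x$ has a unique absolutely continuous invariant probability measure $\mu_x=h_x\,dy$, and this measure is mixing.

**(A2) Nondegeneracy.** For each $x$ and each $e\in\mathbb R^d\setminus\{0\}$, there is no bounded measurable $g$ such that $e\cdot\partial_yv(x,\cdot)=(g\circ T_x)\,T_x'-g$ holds $\mu_x$-a.e.

**(A3) Transversality.** For each $i$ and each endpoint $c$ of $I_i$, one of the following holds.

- The endpoint is *persistent*: $T_i(\cdot,c)$ is constant on $Q$, with value in $\mathcal C$.
- For every $x\in Q$ there is $e\in\mathbb R^d$ such that $|e\cdot J_n|\ge1$ for all $n\ge1$ and all orbits over $x$ starting at $(i,c)$.

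Under (A1), $\bar v$ and $\bar a$ have modulus of continuity $t\log(e+1/t)$ on $Q$. We extend them to bounded functions on $\mathbb R^d$ with the same modulus. Fix a smooth even probability density $\eta$ supported in the unit ball, and put $\eta_s=s^{-d}\eta(\cdot/s)$ and $\bar v_s=\bar v*\eta_s$.

Since $\bar v$ need not be differentiable, we centre the recursion with any $m_\varepsilon\in C^2$ satisfying

$$\sup_Q|m_\varepsilon-\bar v|=o(\varepsilon),\quad |m_\varepsilon|\lesssim1,\quad|\nabla m_\varepsilon|\lesssim\varepsilon^{-1/2},\quad|\nabla^2m_\varepsilon|\lesssim\varepsilon^{-3/2}.\tag{2.1}$$

The choice $m_\varepsilon=\bar v_{\varepsilon^{5/4}}$ always works. The recursion is then

$$x_{k+1}=x_k+\varepsilon\big(v(x_k,y_k)-m_\varepsilon(x_k)\big)+\varepsilon^2a(x_k,y_k),\qquad y_{k+1}=T_{x_k}(y_k).\tag{2.2}$$

If $\bar v$ is smooth, for instance zero, we can take $m_\varepsilon=\bar v$, and (2.2) is exactly (1.1).

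For $\alpha>0$, let $C^{-\alpha}$ be the Hölder–Besov space $B^{-\alpha}_{\infty,\infty}$. When $D$ is a distribution, the *solution* of (1.2) means the limit in law, as $s\to0$, of the Itô diffusions with drift $D*\eta_s$ and covariance $\Sigma$. Stopped solutions are defined in the same way. Section 4 shows that these limits exist.

**Theorem 2.1.** *Assume (A1)–(A3) and (2.1).*

*(i) The matrix $\Sigma$ is positive definite on $Q$ and Hölder continuous of every order less than one. Each $D_j$ exists as the weak-$*$ limit in $L^\infty_{\rm loc}(\operatorname{int}Q)$ of the difference quotients in (1.4) as $t\downarrow0$. The series for $D$ converges in $C^{-\alpha}_{\rm loc}(\operatorname{int}Q)$ for every $\alpha>0$.*

*(ii) Fix $x_0\in U$, let $y_0$ have any absolutely continuous law, and define $X^\varepsilon$ by (2.2). Then $X^\varepsilon$, stopped on leaving $U$, converges in law to the solution of (1.2), started at $x_0$ and stopped on leaving $U$. The convergence is in the sup-norm topology on bounded time intervals.*

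**Remark 2.1.** If $T_x,v,a$ are periodic in $x$ and the assumptions hold on all of $\mathbb R^d$, the limit does not explode. Taking $U$ large then removes the stopping.

**Remark 2.2.** Assumption (A2) is the differentiated form of the condition that $e\cdot v$ is not cohomologous to a piecewise constant function. Assumption (A3) is the usual transversality condition $J_\infty\ne0$ of [3, 8], imposed also on the partial sums. It holds at $(i,c)$ if for each $x$ there is $e$ with

$$|e\cdot\nabla_xT_i(x,c)|>(\lambda-1)^{-1}\max_l\sup_{y\in I_l}|e\cdot\nabla_xT_l(x,y)|.$$

We do not treat slopes $\lambda\le2$ or higher dimensional fast variables.

The probabilistic part of the proof is the following criterion, which involves no dynamics. Periodicity always refers to a fixed lattice.

**Theorem 2.2.** *Let $\Sigma$ be periodic, positive definite and Hölder continuous of every order less than one. Let $D_\varepsilon\in C^{1/2}$ be periodic, with $D_\varepsilon\to D$ in $C^{-1/3}$. For each $\varepsilon$, let $(z_k)$ be adapted to a filtration $(\mathcal H_k)$, with $z_0\to x_0$ in probability. Put $\xi_k=z_{k+1}-z_k$, and let $\Delta=\Delta_\varepsilon\to0$. Suppose that, for some $\alpha\in(0,1/2]$ and uniformly in $k$,*

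$$\mathbf E\big|\Delta^{-1}\mathbf E(\xi_k|\mathcal H_k)-D_\varepsilon(z_k)\big|\to0,\tag{2.3}$$

$$(1+\|D_\varepsilon\|_{C^\alpha})\,\mathbf E\big|\Delta^{-1}\mathbf E(\xi_k\otimes\xi_k|\mathcal H_k)-\Sigma(z_k)\big|\to0,\tag{2.4}$$

$$(1+\|D_\varepsilon\|_{C^{1/2}})\,\Delta^{-1}\mathbf E|\xi_k|^{5/2}\to0.\tag{2.5}$$

*Then $z_{\lfloor\cdot/\Delta\rfloor}$ converges in law to the solution of (1.2) started at $x_0$.*

## 3. Some applications

In this section $d=1$. Where necessary, the data are modified away from $Q\times[0,1]$ to meet the global bounds of Section 2.

### 3.1. Beta transformations

Let $T_x(y)=xy\bmod1$ with $Q\subset(2,\infty)$, and let $v=v(y)$ be smooth and strictly convex on $[0,1]$. Each $T_x$ is mixing for a measure equivalent to Lebesgue measure [26], so (A1) holds. The endpoint $0$ is persistent. At the endpoint $1$ we have $J_n=\sum_{k<n}y_kx^{-k-1}\ge1/x$, so (A3) holds.

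Suppose that $g$ violates (A2) with $e=1$. Iterating its equation along two sequences of inverse branches gives, for almost every $y$,

$$g(y)=\sum_{k\ge1}x^{-k}v'\big(y/x^k\big)=\sum_{k\ge1}x^{-k}v'\big((y+1)/x^k\big).$$

This is impossible, because $v'$ is strictly increasing. Hence Theorem 2.1 applies.

### 3.2. A limit that is not a semi-martingale

Let $v(y)=\cos\pi y$ on $[0,1)$, extended with period one, and put $n_j=(3^j-1)/2$.

**Proposition 3.1.** *For (1.5), with $x_0$ fixed and $y_0$ uniform, $X^\varepsilon$ converges in law to the solution $X$ of (1.2). Its drift is*

$$D(x)=-\frac13\sum_{j\ge1}v(n_jx)+\text{a bounded function},$$

*and $X$ is not a semi-martingale.*

*Proof.* Lebesgue measure is invariant and mixing, $\bar v=0$, and $J_n\ge1/3$. For (A2), the classical derivative $v'$ has Fourier coefficients of modulus $2/|4n^2-1|$. If $v'=3g\circ T_x-g$, then

$$|\hat g(1)|=\tfrac23,\qquad|\hat g(3^l)|\ge3|\hat g(3^{l-1})|-\tfrac23 .$$

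These coefficients are unbounded, which is impossible. So Theorem 2.1 and Remark 2.1 apply.

We have $T_x^jy=3^jy+n_jx \bmod 1$. Let $R_j(x)=\int_0^1v(y)v(3^jy+n_jx)\,dy$. The integrand in (1.4) is $v(3^{j+1}y+n_{j+1}x+tn_jv(y))$. Integrating against a test function and translating $x$ gives

$$D_j=\frac{n_j}{n_{j+1}}R_{j+1}'.$$

Integrating by parts in $y$ and then differentiating in $x$,

$$R_j'(x)=-\frac{n_j}{3^j}\Big(2v(n_jx)+\int_0^1v'(y)\,v(3^jy+n_jx)\,dy\Big)=-v(n_jx)+O(3^{-j}).$$

This proves the formula for $D$.

Next we show that $S=\sum_{j\ge1}v(n_j\cdot)$ is not a measure. We have $\hat v(n)=-4in/(\pi(4n^2-1))$. These numbers have the same argument for all $n>0$, so $|\hat S(n_j)|\ge|\hat v(1)|$ for every $j\geq1$.

Let $\psi$ be a Schwartz function with $\hat\psi(1)=1$ and $\operatorname{supp}\hat\psi\subset[1/2,2]$, and put $\psi^R=R\psi(R\,\cdot)$. The function $\psi^R*v(n\,\cdot)$ vanishes if $n>2R$, and otherwise has $L^2[0,1]$ norm $O((n/R)^{1/2})$. Hence $\psi^R*S$ is bounded in $L^2[0,1]$. If $S$ were a measure, Lebesgue's differentiation theorem would give $\psi^R*S\to0$ almost everywhere as $R\to\infty$, and hence in $L^1$. Taking $R=n_j$ would give $\hat S(n_j)\to0$, a contradiction.

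Let $P$ be a primitive of $D$. Passing to the limit from the mollified equations, $X$ is a regular diffusion whose scale function $\mathfrak s$ satisfies

$$\log \mathfrak s'(x)=-2\int_0^x\Sigma^{-1}\,dP ,$$

where the integral is a Young integral. A regular diffusion on $\mathbb R$ is a semi-martingale only if $\mathfrak s^{-1}$ is locally a difference of convex functions [7, Section 5]. In that case $\log\mathfrak s'$ would have locally bounded variation. So would $P$, since $dP=-\frac12\Sigma\,d\log\mathfrak s'$. But $D$ is not a measure. ∎

### 3.3. Linear response without a diffusion limit

The next example uses the mechanism behind the logarithmic modulus of continuity in [2].

**Proposition 3.2.** *There is a system satisfying (A1) and (A2), with $a=\bar v=m_\varepsilon=0$, $\Sigma$ constant and $h_x(y)$ smooth in $(x,y)$, for which the exit time of $X^\varepsilon$ from $U$ tends to zero in probability.*

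*Proof.* Partition $[0,1)$ into thirds. Let $T(y)=3y+\frac12 \bmod 1$ on $[0,\frac13)$ and $T(y)=3y\bmod1$ elsewhere. This map preserves Lebesgue measure and is mixing. Let $v_0(y)=\cos2\pi y$.

Suppose that $g$ violates (A2) for $(T,v_0)$ with $e=1$. Then $g=\sum_{k\ge1}3^{-k}v_0'\circ\psi^k$ almost everywhere, both for $\psi(y)=(y+1)/3$ and for $\psi(y)=(y+2)/3$. Both sums are continuous. At $y=\frac12$ the first is zero and the second is positive. So (A2) holds.

Let $\phi_x$ be the flow of a smooth $1$-periodic vector field which equals $1$ near $\frac12$ and vanishes near $0,\frac13,\frac23$. For $x$ in a small interval $Q$ around $0$, put

$$T_x=\phi_x\circ T\circ\phi_{-x},\qquad v(x,\cdot)=v_0\circ\phi_{-x}.$$

The frozen systems are smoothly conjugate, so they have all the stated properties. Take $y_0$ uniform. Until the exit time, $w_k=\phi_{-x_k}(y_k)$ satisfies

$$w_{k+1}=T^\varepsilon(w_k):=\phi_{-\varepsilon v_0(w_k)}(Tw_k),\qquad x_{k+1}=x_k+\varepsilon v_0(w_k).$$

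The transfer operators $P_\varepsilon$ of the maps $T^\varepsilon$ have a uniform spectral gap on $BV$, as in (5.1) below. Let $c_\varepsilon$ be the mean of $v_0$ under the invariant density of $T^\varepsilon$. Then

$$c_\varepsilon=\sum_{j\ge0}\int(v_0-c_\varepsilon)\,P_\varepsilon^j(P_\varepsilon1-1)\,dy .$$

The first branch of $T^\varepsilon$ covers $E=[\frac12-\varepsilon,\frac12+\frac\varepsilon2)$ twice, so $P_\varepsilon1-1=\frac13\mathbf 1_E+O(\varepsilon)$ in $BV$. The error term contributes $O(\varepsilon)$ to $c_\varepsilon$.

Let $j_0=\lfloor\log_3(1/\varepsilon)\rfloor-C$, with $C$ a large integer. For $j\le j_0$, the set $(T^\varepsilon)^jE$ lies within $O(3^j\varepsilon)$ of $\frac12$, where $v_0=-1$. Moreover $\|P_\varepsilon^{j_0}\mathbf 1_E\|_{BV}=O(\varepsilon)$. Therefore $c_\varepsilon=-\frac\varepsilon2j_0(1+c_\varepsilon)+O(\varepsilon)$, and so

$$c_\varepsilon=-\tfrac\varepsilon2\log_3(1/\varepsilon)+O(\varepsilon).$$

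For the recursion driven by $T^\varepsilon$, decay of correlations now gives $X^\varepsilon(t)=-\frac t2\log_3(1/\varepsilon)+O(1)$ in $L^2$, for each fixed $t>0$. ∎

## 4. Diffusions with distributional drift

Throughout this section $\Sigma$ is as in Theorem 2.2. We construct the solution of (1.2) in the manner of [17, 29], and include the short argument because we need uniform estimates.

**Lemma 4.1.** *For each $R$ there is $\Lambda>0$ with the following property. If $D$ is periodic and $\|D\|_{C^{-1/3}}\le R$, then*

$$\Lambda u-\tfrac12\Sigma:\nabla^2u-D\cdot\nabla u=D\tag{4.1}$$

*has a unique periodic solution $u\in C^{3/2}(\mathbb R^d;\mathbb R^d)$. It satisfies $\|u\|_{C^{3/2}}\le\frac12$ and depends continuously on $D$. If also $D\in C^\alpha$ with $0<\alpha\le\frac12$, then $\|u\|_{C^{2+\alpha}}\lesssim1+\|D\|_{C^\alpha}$.*

*Proof.* Put $A=\frac12\operatorname{div}(\Sigma\nabla\,\cdot)$. Every periodic $f\in C^{-1/3}$ equals $f_0+\operatorname{div}f_1$, with $f_0$ constant and $f_1\in C^{2/3}$. Let $\Lambda w-Aw=f$.

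The function $w(\Lambda^{-1/2}\cdot)$ solves an equation of the same form with $\Lambda=1$. Its data satisfy $|f_0|+[f_1]_{2/3}\lesssim\Lambda^{-5/6}\|f\|_{C^{-1/3}}$. The energy estimate with weight $e^{-c|x-x_*|}$, after subtracting $f_1(x_*)$, bounds this function in $L^2$ on unit balls. The interior estimates [18, Theorems 8.17 and 8.32] then bound it in $C^{5/3}$. Scaling back,

$$\|(\Lambda-A)^{-1}f\|_{C^{3/2}}\lesssim\Lambda^{-1/12}\|f\|_{C^{-1/3}},\qquad\Lambda\ge1 .$$

We read (4.1) as

$$u=(\Lambda-A)^{-1}\big(D+(D-\tfrac12\operatorname{div}\Sigma)\cdot\nabla u\big).$$

Multiplication is continuous from $C^{-1/3}\times C^{1/2}$ to $C^{-1/3}$ [1, Section 2.8]. For large $\Lambda$ the right side is therefore a contraction on $C^{3/2}$, which proves the first assertions. If $D\in C^\alpha$, uniqueness identifies $u$ with the classical solution. The last bound is then the classical Schauder estimate, since $\|\Lambda u-D-D\cdot\nabla u\|_{C^\alpha}\lesssim1+\|D\|_{C^\alpha}$. ∎

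The map $\Phi=\mathrm{id}+u$ is a $C^1$ diffeomorphism of $\mathbb R^d$, and

$$\tfrac12\Sigma:\nabla^2\Phi+D\cdot\nabla\Phi=\Lambda u.\tag{4.2}$$

Let $Y$ be the diffusion started at $\Phi(x_0)$ with drift $\Lambda u\circ\Phi^{-1}$ and covariance $(\nabla\Phi\,\Sigma\,\nabla\Phi^T)\circ\Phi^{-1}$. These coefficients are bounded, continuous and uniformly elliptic, so the martingale problem is well posed [28].

The process $X=\Phi^{-1}(Y)$ is the solution of (1.2). Indeed, by Itô's formula, the same construction with $D*\eta_s$ produces the classical solution. The transformed coefficients converge uniformly as $s\to0$, so the laws converge.

Since $\Phi(U)$ has $C^1$ boundary, $Y$ enters its exterior immediately after hitting the boundary. Stopping on leaving $U$ is therefore an almost surely continuous operation on the paths of $X$. In particular, the stopped law depends only on the coefficients near $\overline U$.

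*Proof of Theorem 2.2.* Let $u_\varepsilon$ and $\Phi_\varepsilon$ correspond to $D_\varepsilon$, with a common $\Lambda$. Put $\tilde\xi_k=\Phi_\varepsilon(z_{k+1})-\Phi_\varepsilon(z_k)$. By Lemma 4.1,

$$\tilde\xi_k=\nabla\Phi_\varepsilon(z_k)\xi_k+\tfrac12\nabla^2\Phi_\varepsilon(z_k):\xi_k\otimes\xi_k+O\big((1+\|D_\varepsilon\|_{C^{1/2}})|\xi_k|^{5/2}\big),$$

and $|\nabla^2\Phi_\varepsilon|\lesssim1+\|D_\varepsilon\|_{C^\alpha}$. Also $\tilde\xi_k^{\otimes2}=(\nabla\Phi_\varepsilon(z_k)\xi_k)^{\otimes2}+O(|\xi_k|^{5/2})$. Using (4.2) and (2.3)–(2.5),

$$\mathbf E(\tilde\xi_k|\mathcal H_k)=\Delta\,\Lambda u_\varepsilon(z_k)+o(\Delta),$$

$$\mathbf E(\tilde\xi_k^{\otimes2}|\mathcal H_k)=\Delta\,(\nabla\Phi_\varepsilon\Sigma\nabla\Phi_\varepsilon^T)(z_k)+o(\Delta),$$

with errors in $L^1$, uniformly in $k$. Moreover $\sum_{k\le t/\Delta}\mathbf E|\tilde\xi_k|^{5/2}\to0$, and $u_\varepsilon\to u$ in $C^1$.

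Thus the conditional means and covariances of the chain $\Phi_\varepsilon(z_k)$ converge to the coefficients of $Y$, and its jumps are negligible. By [16, Theorem 7.4.1], $\Phi_\varepsilon(z_{\lfloor\cdot/\Delta\rfloor})$ converges in law to $Y$. Applying $\Phi_\varepsilon^{-1}$ finishes the proof. ∎

## 5. Standard pairs

From now on the assumptions of Theorem 2.1 are in force, and $\varepsilon$ is small. Fix open sets $U\Subset U_1\Subset U_2\Subset\operatorname{int}Q$. We use the scales

$$K=\lceil\log^2\varepsilon\rceil,\qquad L=\lceil\varepsilon^{-\kappa}\rceil,\qquad r=\varepsilon L^4,\qquad M=L^{10},\qquad N=M+2K .$$

The constant $\kappa>0$ is taken so small that $N^p\varepsilon^c\to0$ for the finitely many pairs $p,c>0$ for which we need this. None of these pairs depends on $\kappa$. We write $A\prec B$ if $A\lesssim K^pB$ for some fixed $p$. Note that $\theta^K$ is smaller than any power of $\varepsilon$ when $\theta<1$.

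### 5.1. The frozen maps

Let $\|g\|_{BV}=\|g\|_1+\operatorname{Var}g$, where functions on $[0,1)$ are extended by zero. Let $P_x$ be the transfer operator of $T_x$. By (A1), compactness and [19, 20, 22], there is $\theta<1$ such that, uniformly in $x,x'\in Q$,

$$\Big\|P_x^ng-h_x\!\int g\Big\|_{BV}\lesssim\theta^n\|g\|_{BV},\qquad\|(P_x-P_{x'})g\|_1\lesssim|x-x'|\,\|g\|_{BV}.\tag{5.1}$$

Telescoping up to time of order $\log(1/t)$, where $t=|x-x'|$, gives

$$\|h_x-h_{x'}\|_1\lesssim t\log(e+1/t),\qquad|\Sigma(x)-\Sigma(x')|\lesssim t\log^2(e+1/t).$$

Put $S_n=\sum_{k<n}b(x,T_x^k\,\cdot)$. Applying (5.1) twice to each correlation shows that, for a probability density $\rho$,

$$\int S_n\otimes S_n\,\rho\,dy=n\Sigma(x)+O(\|\rho\|_{BV}).\tag{5.2}$$

### 5.2. Pairs and their images

Let $F_\varepsilon$ be the map defining (2.2). Put $\tilde m=\bar v_{\varepsilon^{1/4}}$, so that $|\tilde m-\bar v|\prec\varepsilon^{1/4}$, $|\nabla\tilde m|\prec1$ and $|\nabla^2\tilde m|\prec\varepsilon^{-1/4}$. We compare $F_\varepsilon$ with three simpler maps:

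$$F(x,y)=\big(x+\varepsilon(v(x,y)-\tilde m(x)),\,T_xy\big),\qquad F_0(x,y)=(x,T_xy),$$

$$\hat F_{x_*}(x,y)=\big(x+\varepsilon b(x_*,y),\,T_{x_*}y\big).$$

A map is *$\gamma$-admissible* if its branches are $(x+B_i,T_i(x,y))$, or $(x+B_i,T_i(x_*,y))$ for a fixed $x_*$, where

$$|B_i|+|\partial_yB_i|+|\partial_y^2B_i|+|\nabla_x\partial_yB_i|\le C_0\varepsilon,\qquad|\nabla_xB_i|+\gamma|\nabla_x^2B_i|\le\varepsilon^{1/3}.$$

Fix $C_0$ large and put $C_1=10C_0$. Then $F_\varepsilon$ is $C_1\varepsilon$-admissible, and the other three maps are $1$-admissible.

Let $\mathcal G(\gamma)$ be the set of $G\in C^{1,1}(\mathbb R;\mathbb R^d)$ with $|G'|\le\gamma$ and $|G''|\le C_2\gamma$, where $C_2$ is chosen below. A *pair* $\ell=(G,\rho)$ consists of such a curve and a possibly signed density $\rho\in BV$ supported in one $I_i$. It defines the measure

$$\ell(f)=\int f(G(y),y)\,\rho(y)\,dy .$$

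The pair is *flat* if $G$ is constant. Only $G|_{[0,1]}$ affects the measure, so when convenient we alter $G$ outside $[0,1]$ to keep it within $2\gamma$ of $G(0)$.

A *family* is a sum or integral of pairs. Its *size* is the sum of the norms $\|\rho\|_{BV}$, and its *mass* is the sum of the norms $\|\rho\|_1$. A density on $[0,1)$ is treated as the family of its $q$ restrictions.

**Lemma 5.1.** *There are $C_2$, $\gamma_0>0$ and $\theta<1$ such that the following holds for $C_1\varepsilon\le\gamma\le\gamma_0$. Under $n$ steps of a $\gamma$-admissible map, a family with curves in $\mathcal G(\gamma)$ becomes a family with curves in $\mathcal G(\max\{(3/4)^n\gamma,C_1\varepsilon\})$. The mass is preserved, and the new size is $\lesssim\theta^n\cdot\mathrm{size}+\mathrm{mass}$.*

*Proof.* Let $(p(y),t(y))$ be the image of $(G(y),y)$ under the relevant branch. If $\gamma_0$ is small and $C_2\gamma_0\le1$, then $|t'|\ge\lambda'>2$ and $|t''|\le C$, with $C$ independent of $C_2$. Also $|p'|\le1.2\gamma$ and $|p''|\le1.2C_2\gamma$. The new curve $p\circ t^{-1}$ therefore has first derivative at most $0.6\gamma$ and second derivative at most $(0.3C_2+C)\gamma$. For large $C_2$ it lies in $\mathcal G(3\gamma/4)$.

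The new density $t_*\rho=(\rho/|t'|)\circ t^{-1}$ has variation at most $\operatorname{Var}\rho/\lambda'+C\|\rho\|_1$. Cut it at the points of $\mathcal C$ and translate the pieces into $[0,1)$. For any interval $I$,

$$\operatorname{Var}(\mathbf 1_Ig)\le2\operatorname{Var}_{\operatorname{int}I}g+2|I|^{-1}\|\mathbf 1_Ig\|_1 .$$

So the pieces have total variation at most $(2/\lambda')\operatorname{Var}\rho+C'\|\rho\|_1$. Now iterate. ∎

We index the image pairs $(G_\omega,\rho_\omega)$ by the words $\omega$ that record the branches and translations used. We decrease $\gamma_0$ so that the $5\gamma_0$-neighbourhood of $U_2$ lies in $Q$.

### 5.3. Comparison of dynamics

Put $\operatorname{osc}(f,\delta)=\sup\{|f(x,y)-f(x',y)|:|x-x'|\le\delta\}$. No regularity of $f$ in $y$ will be needed.

**Lemma 5.2.** *Let $C_1\varepsilon\le\gamma\le\gamma_0$ and $n\le\varepsilon^{-1/3}$. Let $\ell=(G,\rho)$ and $\tilde\ell=(\tilde G,\rho)$, with $G,\tilde G\in\mathcal G(\gamma)$ and $\|G-\tilde G\|_{C^1}\le\delta_1$. Let $H,\tilde H$ be $\gamma$-admissible, and write $(E_1,E_2)$ for the slow and fast components of the difference of their branches. Suppose that*

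$$|E_l|+|\partial_yE_l|+\gamma|\nabla_xE_l|\le\delta_l,\qquad l=1,2,$$

*for $x$ within $C_0\varepsilon n$ of the range of $\tilde G$. Then, with $\delta=(n+1)(\delta_1+\gamma\delta_2)$,*

$$|\ell(f\circ H^n)-\tilde\ell(f\circ\tilde H^n)|\lesssim\big(\operatorname{osc}(f,\delta)+n(\delta+\delta_2)\|f\|_\infty\big)\|\rho\|_{BV}.$$

*Proof.* Consider one step applied to two curves in $\mathcal G(\gamma')$, $C_1\varepsilon\le\gamma'\le\gamma$, at $C^1$ distance $d_0$. In the notation of the previous proof,

$$\|p-\tilde p\|_{C^1}\le(1+C\varepsilon^{1/3})d_0+C\delta_1,\qquad\|t-\tilde t\|_{C^1}+\|t^{-1}-\tilde t^{-1}\|_{C^1}\lesssim d_0+\delta_2 .$$

Since $|\tilde p'|+|\tilde p''|\lesssim\gamma'$, the new curves are at distance at most

$$(1+C\gamma'+C\varepsilon^{1/3})d_0+C(\delta_1+\gamma\delta_2).$$

By Lemma 5.1, the successive values of $\gamma'+\varepsilon^{1/3}$ have bounded sum. Hence $\|G_\omega-\tilde G_\omega\|_{C^1}\lesssim\delta$ for all words of length at most $n$.

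For the densities, put $t_s=(1-s)t+s\tilde t$. Then $\partial_s(t_s)_*\rho=-\partial_y(t_s)_*((\tilde t-t)\rho)$, and so

$$\|t_*\rho-\tilde t_*\rho\|_1\lesssim\|t-\tilde t\|_{C^1}\|\rho\|_{BV}.$$

Let $\nu_k=\sum_{|\omega|=k}(\tilde G_\omega,\rho_\omega)$. Its curves come from $(\tilde\ell,\tilde H)$ and its densities from $(\ell,H)$. The families $\tilde H_*\nu_k$ and $\nu_{k+1}$ have the same curves. By the last display and Lemma 5.1, they differ in total variation by $\lesssim(\delta+\delta_2)\|\rho\|_{BV}$. Finally, $\nu_0=\tilde\ell$ and $|\nu_n(f)-\ell(f\circ H^n)|\lesssim\operatorname{osc}(f,\delta)\|\rho\|_1$. Summing over $k$ proves the lemma. ∎

We record two consequences. Let $x_*\in U_2$ and $n\le N$, and let $\ell=(G,\rho)$ with $G\in\mathcal G(C_1\varepsilon)$ and $|G(0)-x_*|\le\varepsilon^{1/2}$. Any two of $F_\varepsilon,F,\hat F_{x_*}$ satisfy the hypotheses with $\delta_1\prec\varepsilon^{5/4}$ and $\delta_2\lesssim\varepsilon^{1/2}$. For $F_\varepsilon$ and $F$ we can take $\delta_2=0$. Hence

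$$|\ell(f\circ F_\varepsilon^n)-\ell(f\circ F^n)|\lesssim\big(\operatorname{osc}(f,\varepsilon^{6/5})+\varepsilon^{6/5}\|f\|_\infty\big)\|\rho\|_{BV},\tag{5.3}$$

and, for $H=F_\varepsilon$ or $H=F$,

$$|\ell(f\circ H^n)-\ell(f\circ\hat F_{x_*}^n)|\lesssim\big(\operatorname{osc}(f,\varepsilon^{6/5})+\varepsilon^{2/5}\|f\|_\infty\big)\|\rho\|_{BV}.\tag{5.4}$$

Here $f$ need only be controlled over a ball of radius $O(\varepsilon(n+1))$ around $G(0)$, since we may compose it with the projection onto that ball.

**Lemma 5.3.** *Let $H\in\{F_\varepsilon,F\}$ be $\gamma$-admissible, with $C_1\varepsilon\le\gamma\le\gamma_0$. Let $\nu$ be a family of size $Z$ with curves in $\mathcal G(\gamma)$, supported over the $\gamma_0$-neighbourhood of $U_2$. Then, after increasing $\theta<1$,*

$$|\nu(f\circ H^n)|\lesssim(\theta^n+\varepsilon K^3)Z,\qquad n\le N,\quad f\in\{b,\ a-\bar a\}.$$

*Proof.* Let $n'=\min\{\lfloor n/2\rfloor,K\}$. After $n-n'$ steps the size is $O(Z)$, and the curves lie in $\mathcal G(\gamma')$ with $\gamma'=\max\{(3/4)^{n/2}\gamma,C_1\varepsilon\}$.

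For the last $n'$ steps, compare each pair $(G,\rho)$ under $H$ with the flat pair $(G(0),\rho)$ under $F_0$. Lemma 5.2 applies with $\delta_1\lesssim\gamma'$ and $\delta_2=0$. The error is $\lesssim(n'+1)^2\gamma'\log(e+1/\gamma')\|\rho\|_{BV}$. By (5.1), the flat pair contributes $O(\theta^{n'}\|\rho\|_{BV})$. ∎

## 6. Local equilibrium

Define the effective drift

$$d_\varepsilon(x)=\varepsilon^{-1}\int b\big(F^N(x,y)\big)\,h_x(y)\,dy,\qquad x\in U_2 .$$

Lemma 5.3 gives $|d_\varepsilon|\prec1$. We show in this section that every pair near $x$ has nearly the same effective drift. This requires a bound on the twisted operators $P_{x,\zeta}g=P_x(e^{i\zeta\cdot b(x,\cdot)}g)$.

**Lemma 6.1.** *There is $c>0$ such that, for $x\in Q$, $|\zeta|\le1/\varepsilon$ and $n\le1/\varepsilon$,*

$$\|P_{x,\zeta}^ng\|_1\lesssim\big(e^{-c(1\wedge|\zeta|^2)n/K}+\varepsilon\big)\|g\|_{BV}.$$

*Consequently, $\Sigma(x)$ is positive definite.*

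*Proof.* Lemma 5.1, applied to $\hat F_x$, gives expansions

$$P_{x,\zeta}^k\rho=\sum_{|\omega|=k}\rho_\omega e^{i\zeta\cdot s_\omega},\qquad|s_\omega'|+|s_\omega''|\lesssim1,\tag{6.1}$$

where $s_\omega$ is $S_k$ composed with an inverse branch of $T_x^k$.

Refine $\{I_i\}$ into intervals of length between $\varepsilon^4/2$ and $\varepsilon^4$. Let $\rho$ be the uniform probability density on one of them. Then $\sum_{|\omega|=K}\|\rho_\omega\|_{BV}\lesssim1$.

*Step 1: the slopes $s_\omega'$ are spread out.* For a unit vector $e$, define

$$R_k=\sum_{|\omega|=k}\rho_\omega,\qquad V_k=\sum_{|\omega|=k}\rho_\omega\,e\cdot s_\omega',\qquad W_k=\sum_{|\omega|=k}\rho_\omega(e\cdot s_\omega')^2 .$$

Then $|V_k|+W_k\lesssim R_k$ and $V_k^2\le R_kW_k$. With $\tau=e\cdot\partial_yv(x,\cdot)$, the chain rule gives

$$V_{k+1}=P_x\Big(\frac{V_k+\tau R_k}{T_x'}\Big),\qquad W_{k+1}=P_x\Big(\frac{W_k+2\tau V_k+\tau^2R_k}{(T_x')^2}\Big).$$

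These recursions contract in $L^1$, and $\|R_k-h_x\|_1=o(1)$ for $k\ge K/2$. So, as $\varepsilon\to0$, $(V_K,W_K)$ converges in $L^1$ to the fixed point $(V,W)$ obtained with $R=h_x$. The convergence is uniform in $x$, $e$ and $\rho$.

The operator $P_x$ is strongly continuous in $x$ on $L^1$, so the fixed point is continuous in $(x,e)$. The same is then true of the nonnegative number $\int(h_xW-V^2)$.

Suppose that this number vanishes. Then $V=gh_x$ and $W=g^2h_x$ for some bounded $g$. With $\tilde g=(g+\tau)/T_x'$, the fixed point equations read $P_x(\tilde gh_x)=gh_x$ and $P_x(\tilde g^2h_x)=g^2h_x$. They imply $\int(\tilde g-g\circ T_x)^2d\mu_x=0$, contrary to (A2).

By compactness, with $f_{\omega\omega'}=e\cdot(s_\omega-s_{\omega'})$,

$$\sum_{|\omega|=|\omega'|=K}\int\rho_\omega\rho_{\omega'}(f_{\omega\omega'}')^2=2\int(R_KW_K-V_K^2)\ge c>0.\tag{6.2}$$

*Step 2: cancellation.* Put

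$$\Gamma(t)=\int\big(R_K^2-|P_{x,te}^K\rho|^2\big)=\sum_{\omega,\omega'}\int\rho_\omega\rho_{\omega'}(1-\cos tf_{\omega\omega'}).$$

The integrands are nonnegative. Inserting the bounded factor $(f_{\omega\omega'}')^2$ therefore gives a lower bound, up to a constant. Integration by parts shows that

$$\Big|\int\rho_\omega\rho_{\omega'}(f_{\omega\omega'}')^2\cos tf_{\omega\omega'}\Big|\le t^{-1}\operatorname{Var}(\rho_\omega\rho_{\omega'}f_{\omega\omega'}')\lesssim t^{-1}\|\rho_\omega\|_{BV}\|\rho_{\omega'}\|_{BV}.$$

By (6.2), $\Gamma(t)\gtrsim1$ for all $t$ larger than a fixed $t_0$. Since $\Gamma(lt)\le l^2\Gamma(t)$ for integers $l$, we get $\Gamma(t)\gtrsim1\wedge t^2$ for all $t>0$. As $R_K$ is bounded, it follows that $\|P_{x,\zeta}^K\rho\|_1\le1-c(1\wedge|\zeta|^2)$.

*Step 3: iteration.* Replacing $g$ by its averages over the small intervals gives

$$\|P_{x,\zeta}^Kg\|_1\le\big(1-c(1\wedge|\zeta|^2)\big)\|g\|_1+\varepsilon^4\operatorname{Var}g .$$

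By (6.1), $\operatorname{Var}P_{x,\zeta}^kg\lesssim(1+|\zeta|)\|g\|_{BV}$ for every $k$. Iterating proves the estimate.

Finally, suppose that $e\cdot\Sigma(x)e=0$. By (5.2), $e\cdot S_n$ is bounded in $L^2$. For some small fixed $t>0$ we then have $|\int P^n_{x,te}1|\ge\frac12$ for all $n$. This contradicts the estimate with $n=M$. ∎

**Proposition 6.1.** *Let $x\in U_2$, and let $\ell=(G,\rho)$ be a probability pair with $G\in\mathcal G(C_1\varepsilon)$ and $|G(0)-x|\le2r$. Then*

$$|\varepsilon^{-1}\ell(b\circ F_\varepsilon^N)-d_\varepsilon(x)|\prec L^{-1/(2d)}\|\rho\|_{BV}.$$

*Proof.* Put $Z=\|\rho\|_{BV}\ge1$, $\ell_0=(x,h_x)$ and $\delta=\varepsilon/L$. All convolutions act in the slow variable.

*Step 1: a local limit estimate.* We claim that

$$\big\|\big((\hat F_x^M)_*(\ell-\ell_0)\big)*\eta_\delta\big\|_{TV}\prec L^{-1/(2d)}Z.\tag{6.3}$$

Write the slow variable as $x+\varepsilon s$, and let $p(s,y)$ be the density of this measure. With $\hat\eta(\zeta)=\int e^{i\zeta\cdot s}\eta(s)\,ds$,

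$$\int e^{i\zeta\cdot s}p(s,\cdot)\,ds=\hat\eta(\zeta/L)\,P_{x,\zeta}^Mg_\zeta,\qquad g_\zeta=e^{i\zeta\cdot(G-x)/\varepsilon}\rho-h_x .$$

Here $\|g_\zeta\|_{BV}\lesssim(1+|\zeta|)Z$. There are three ranges of frequencies.

- If $|\zeta|\le KM^{-1/2}$, drop the phases during the first $K$ steps. This gives $\|P_{x,\zeta}^Mg_\zeta\|_1\le\|P_{x,\zeta}^Kg_\zeta\|_1\lesssim\theta^KZ+|\zeta|L^4\prec Z/L$.
- If $KM^{-1/2}\le|\zeta|\le L^2$, Lemma 6.1 gives the bound $O(\varepsilon L^2Z)$.
- The integral of $|\hat\eta(\zeta/L)|$ over $|\zeta|\ge L^2$ is smaller than any power of $1/L$.

Fourier inversion yields $\sup_s\|p(s,\cdot)\|_1\prec M^{-d/2}L^{-1}Z$. So the ball $|s|\le M^{1/2}L^{1/(2d)}$ contributes $\prec L^{-1/2}Z$ to (6.3). By (5.2) and Chebyshev's inequality, its complement contributes $\lesssim L^{-1/d}Z$. This proves (6.3).

Now let $\sigma=F^M_*(\ell-\ell_0)$, a family of size $O(Z)$. If $|f|\le1$, then $\operatorname{osc}(f*\eta_\delta,\varepsilon^{6/5})\lesssim L\varepsilon^{1/5}$. Hence (5.4) and (6.3) give

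$$\|\sigma*\eta_\delta\|_{TV}\prec L^{-1/(2d)}Z.\tag{6.4}$$

*Step 2: gaining a factor $\varepsilon$.* By (5.3), it is enough to show that

$$|\sigma(b\circ F^{2K})|\prec\varepsilon L^{-1/(2d)}Z .$$

The measure $\sigma*\eta_\delta$ is an average of translates of $\sigma$ by at most $\delta$. By Lemma 5.2,

$$|(\sigma-\sigma*\eta_\delta)(b\circ F^{2K})|\prec\delta Z=\varepsilon Z/L .$$

The density of $\sigma*\eta_\delta$ at $(x',y)$ is $\sum_\omega\eta_\delta(x'-G_\omega(y))\rho_\omega(y)$. Regard it as a family of flat pairs indexed by $x'$. This family has size $\lesssim(1+\varepsilon/\delta)Z\lesssim LZ$, and its mass is the left side of (6.4). By Lemma 5.1, after $K$ steps its size is $\prec L^{-1/(2d)}Z$. Lemma 5.3, applied to the remaining $K$ steps, gives the required bound. ∎

## 7. Properties of the drift

We now prove that $d_\varepsilon$ converges as a distribution. This is the only section that uses (A3).

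### 7.1. Transversal measures

A *$\delta_0$-orbit* is defined like an orbit, with $y_k\in\overline{I_{i_k}}$ relaxed to $\operatorname{dist}(y_k,I_{i_k})\le\delta_0$. There are $\delta_0>0$ and a finite cover of $Q$ by open balls $O$ with the following property. For each $O$ and each nonpersistent $(i,c)$ there is a vector $e$ such that

$$|e\cdot J_n|\ge\tfrac12\tag{7.1}$$

for all $x\in O$, all $n\ge1$ and all $\delta_0$-orbits starting at $(i,c)$. This follows from (A3) by compactness. Indeed, limits of $\delta_0$-orbits as $\delta_0\to0$ are orbits, and the terms of $J_n$ decay uniformly like $\lambda^{-k}$.

Take a segment of points $(x+te,c)$ in $O\times\{c\}$. Follow it for $n\ge1$ steps of $F_0$, along orbits that share the same word. The result is a curve $(x+te,y_n(t))$ with

$$y_n'=\Pi_n\,e\cdot J_n .$$

By (7.1), $|y_n'|$ is comparable to $|\Pi_n|\ge\lambda^n$. The relation $y_{n+1}''=\partial_yT_{i_n}\,y_n''+O(\Pi_n^2)$ gives $|y_n''|\lesssim\Pi_n^2$. So the curve is a graph $x=G(y)$ with

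$$|G'|+|G''|\lesssim\lambda^{-n}.\tag{7.2}$$

The same bounds hold along $\delta_0$-orbits.

We call these curves, together with the flat segments, *arcs*. A *transversal measure* is a family of pairs carried by arcs. We write $\|\sigma\|_{\mathcal T}$ for the infimum of the sizes of such representations of $\sigma$.

**Lemma 7.1.** *Let $\sigma$ be a transversal measure.*

*(a) We have $\|(F_0)_*\sigma\|_{\mathcal T}\lesssim\|\sigma\|_{\mathcal T}$, and the same holds for each branch of $F_0$. Also $\|g\sigma\|_{\mathcal T}\lesssim\|g\|_{C^1}\|\sigma\|_{\mathcal T}$.*

*(b) The $y$-marginal of $|\sigma|$ has a density bounded by $\|\sigma\|_{\mathcal T}$.*

*(c) There is $n_0$ with the following property. Let $S(x,y)=(x+\beta(x,y),y)$, with $\|\beta\|_{C^2}$ sufficiently small. Then $(F^{n_0}\circ S)_*\sigma$ is a family of size $\lesssim\|\sigma\|_{\mathcal T}$, with curves in $\mathcal G(\gamma_0)$.*

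*Proof.* On a nonflat arc,

$$\frac{dy_{n+1}}{dy_n}=\partial_yT_{i_n}\,\frac{e\cdot J_{n+1}}{e\cdot J_n}.$$

This is bounded above and away from zero in modulus, and by (7.2) its derivative is bounded. The same is clear on flat arcs. The variation estimates in the proof of Lemma 5.1 now give (a). Part (b) follows from $\sup|\rho|\le\|\rho\|_{BV}$.

For (c), choose $n_0$ so that the bound in (7.2) is below $\gamma_0/2$ for $n\ge n_0$. The branches of $F^l\circ S$, $l\le n_0$, are $C^2$-close to those of $F_0^l$. So the word followed by a point of an arc under $F^{n_0}\circ S$ defines a $\delta_0$-orbit for $F_0$.

For the unperturbed branches, the derivatives $dy_{n+l}/dy_n$ at that point are bounded away from zero, and the final curve satisfies $|G'|+|G''|\le\gamma_0/2$. These bounds involve only two derivatives, so they survive the perturbation with the loss of a factor two. Each of the $n_0$ steps is thus monotone on each piece, and increases the size by a bounded factor. Extend the final curves affinely to $\mathbb R$. ∎

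Let $p$ be a function supported over a compact subset of $U_2$. Put

$$|\!|\!|p|\!|\!|=\|p\|_{\mathcal T}+\|\nabla p\|_{\mathcal T},$$

where the gradient is taken in the open strips $\mathbb R^d\times\operatorname{int}I_i$. Jumps between strips do not contribute to $\nabla_xp$.

For a branch $\omega=(i,l)$, $l\in\mathbb Z$, let $\Psi_\omega(x,y)=(x,T_i(x,y)-l)$. Let $p^\omega$ be the restriction of $(\Psi_\omega)_*(\mathbf 1_{I_i}p)$ to $\mathbb R^d\times[0,1)$. Then $(F_0)_*p=\sum_\omega p^\omega$, with a bounded number of terms.

**Lemma 7.2.** *We have $|\!|\!|p^\omega|\!|\!|\lesssim|\!|\!|p|\!|\!|$.*

*Proof.* Let $g=\mathbf 1_{I_i}p$. By the chain rule, $\nabla(\Psi_\omega)_*g=(\Psi_\omega)_*(A\nabla g+A'g)$, with $A,A'$ smooth and bounded. Lemma 7.1(a) handles $g$ and the part of $\nabla g$ inside the strip. What remains are the boundary terms $\pm p(x,c)\,dx\,\delta_c(dy)$, where $p(\cdot,c)$ is the trace at an endpoint $c$ of $I_i$.

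If $(i,c)$ is persistent, the image of this term lies on the boundary of a strip and does not count.

Suppose that $(i,c)$ is not persistent. By Lemma 7.1(b), $\|p(\cdot,y)\|_{BV(\mathbb R^d)}\lesssim|\!|\!|p|\!|\!|$ for almost every $y$. By lower semicontinuity, the same bound holds for the trace. Split the trace using a partition of unity subordinate to the balls $O$, and slice each part along the lines parallel to the corresponding $e$. This writes the boundary term as a superposition of segments, whose densities have total $BV$ norm $\lesssim|\!|\!|p|\!|\!|$. Their images are arcs with $n=1$ and $|y_1'|\ge\lambda/2$, which gives the bound. ∎

### 7.2. The response series

Fix $\varphi\in C^1$ with compact support in $U_2$, and write $\varphi h$ for the density $\varphi(x)h_x(y)$. For a bounded function $m$, put

$$F_{[m]}(x,y)=\big(x+\varepsilon(v(x,y)-m(x)),T_xy\big).$$

For $H\in\{F,F_0\}$ and $j<N$, define

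$$A_j^H(p,m)=\varepsilon^{-1}\iint\big(v\circ H^j\circ F_{[m]}-v\circ H^j\circ F_0\big)\,p\,dx\,dy .$$

Set $A_j=A_j^F(\varphi h,\tilde m)$. Note that $A_j^{F_0}(\varphi h,\bar v)$ is the difference quotient in (1.4) with $t=\varepsilon$, tested against $\varphi$.

**Lemma 7.3.** *There are $\vartheta<1$ and $c>0$, independent of $\kappa$, such that for $j<N$,*

$$|A_j|\lesssim(j+1)^2\|\varphi\|_1,\qquad|A_j|\lesssim(\vartheta^j+N^2\varepsilon^c)\|\varphi\|_{C^1}.$$

*The first bound also holds for $A_j^{F_0}(\varphi h,\bar v)$. For fixed $j$, these two quantities converge to the same limit as $\varepsilon\to0$.*

*Proof. Step 1: approximation.* Fix $x$. The images of the flat pair $(x,p(x,\cdot))$ under $F_0$, $F_{[m]}$ and $F_{[m']}$ have the same densities. The curves of the first two are $O(\varepsilon)$ apart in $C^1$, and those of the last two are $\varepsilon|m(x)-m'(x)|$ apart. Put $[p]=\int\|p(x,\cdot)\|_{BV}\,dx$. Lemma 5.2 gives

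$$|A_j^H(p,m)|\lesssim(j+1)^2[p],$$

$$|A_j^H(p,m)-A_j^H(p,m')|\lesssim(j+1)^2\|m-m'\|_\infty[p].$$

This proves the first bound.

For $k\ge0$, let $p_k=\varphi(x)P_x^k1$ and $m^k=\bar v_{\theta^{2k}}$. Then $[p_k-\varphi h]\lesssim\theta^k\|\varphi\|_1$, $|m^k-\bar v|\lesssim\theta^k$ and $\|m^k\|_{C^3}\lesssim\theta^{-6k}$. Define the signed measure

$$\sigma_k=\varepsilon^{-1}\big((F_{[m^k]})_*p_k-(F_0)_*p_k\big).$$

For $m=\tilde m$ or $m=\bar v$, the bounds above give

$$|A_j^H(\varphi h,m)-\sigma_k(v\circ H^j)|\lesssim(j+1)^2(\theta^k+\varepsilon^{1/5})\|\varphi\|_1.\tag{7.3}$$

*Step 2: the structure of $\sigma_k$.* Normalize $\|\varphi\|_{C^1}=1$. Let $\beta_\omega=(v_i-m^k)\circ\Psi_\omega^{-1}$ and $S_{\omega,s}(x,y)=(x+s\varepsilon\beta_\omega,y)$. The branches of $F_{[m^k]}$ are $S_{\omega,1}\circ\Psi_\omega$. For smooth $f$,

$$\partial_s(f\circ S_{\omega,s})=\varepsilon\,\Theta_{\omega,s}\cdot\nabla_x(f\circ S_{\omega,s}),\qquad\Theta_{\omega,s}=(I+s\varepsilon\nabla_x\beta_\omega)^{-1}\beta_\omega .$$

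Integrating in $s$, and by parts in $x$, gives the identity of measures

$$\sigma_k=-\sum_\omega\int_0^1(S_{\omega,s})_*\operatorname{div}_x\big(\Theta_{\omega,s}\,p_k^\omega\big)\,ds.\tag{7.4}$$

This is valid when $\varepsilon\theta^{-6k}$ is small, and then $\|\Theta_{\omega,s}\|_{C^2}\lesssim\theta^{-6k}$.

We have $p_k=(F_0^k)_*p_0$ and $|\!|\!|p_0|\!|\!|\lesssim1$. By Lemmas 7.1(a) and 7.2, there is $C_*\ge\theta^{-6}$ such that

$$\|\operatorname{div}_x(\Theta_{\omega,s}\,p_k^\omega)\|_{\mathcal T}\lesssim C_*^k\qquad\text{whenever }C_*^{4k}\le\varepsilon^{-1/2}.\tag{7.5}$$

*Step 3: convergence.* Fix $j$ and $k$, and let $\varepsilon\to0$. Then $\Theta_{\omega,s}\to\beta_\omega$ in $C^1$. Also $v\circ H^j\circ S_{\omega,s}\to v\circ F_0^j$ at every point whose $F_0$-orbit avoids $\mathbb R^d\times\mathcal C$. By Lemma 7.1(a) and (b), such points have full measure for $|p_k^\omega|+|\nabla_xp_k^\omega|$.

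Dominated convergence in (7.4) shows that $\sigma_k(v\circ H^j)$ has a limit that does not depend on $H$. Letting $k\to\infty$ in (7.3) proves the last assertion.

*Step 4: decay.* Let $j\ge n_0$, and let $k\le j$ be as in (7.5). Write $v=b+\bar v$. By (7.4), (7.5), Lemma 7.1(c) and Lemma 5.3,

$$|\sigma_k(b\circ F^j)|\lesssim C_*^k(\theta^j+\varepsilon K^3).$$

Since $\|\sigma_k\|_{TV}\lesssim C_*^k$, we also have $|\sigma_k(\bar v\circ F^j-\bar v)|\prec C_*^k\varepsilon N$.

It remains to bound $\sigma_k(\bar v)$. With $s=C_*^{-2k}$,

$$|\sigma_k(\bar v-\bar v_s)|\lesssim C_*^ks\log(e+1/s)\lesssim(k+1)\theta^k .$$

By the definition of $\sigma_k$ and Taylor's formula,

$$\sigma_k(\bar v_s)=\int\varphi(x)\,\nabla\bar v_s(x)\Big(\int(v-m^k)\,P_x^k1\,dy\Big)dx+O(\varepsilon s^{-2}).$$

The inner integral is $O(\theta^k)$, $|\nabla\bar v_s|\lesssim k+1$, and $\varepsilon s^{-2}\le\varepsilon^{1/2}$. Together with (7.3), these estimates give

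$$|A_j|\lesssim(j+1)^2\theta^k+C_*^k\theta^j+N^2\varepsilon^{1/5}.$$

Choose $k=\lfloor c_1\min\{j,\log(1/\varepsilon)\}\rfloor$, where $c_1\in(0,1)$ is so small that $C_*^{c_1}\le\theta^{-1/2}$ and $8c_1\log C_*\le1$. This proves the second bound for $j\ge n_0$. For $j<n_0$ it follows from the first. ∎

**Proposition 7.1.** *Theorem 2.1(i) holds. Moreover, for $\chi\in C_c^\infty(U_2)$,*

$$\chi\,(d_\varepsilon*\eta_r)\to\chi\sum_{j\ge0}D_j\quad\text{in }C^{-1/3}.$$

*Proof.* The assertions about $\Sigma$ were proved in Sections 5.1 and 6. By Lemma 7.3, the weak-$*$ limits $D_j$ exist on $U_2$ and satisfy

$$\|D_j\|_\infty\lesssim(j+1)^2,\qquad|\langle D_j,\varphi\rangle|\lesssim\vartheta^j\|\varphi\|_{C^1}.$$

Say that $\varphi$ has *scale* $s\le1$ if $\|\varphi\|_1\lesssim1$ and $\|\varphi\|_{C^1}\lesssim s^{-d-1}$. To bound a distribution in $C^{-\alpha}$, $0<\alpha<1$, it is enough to bound its values on such functions by $O(s^{-\alpha})$. Interpolating the two estimates gives

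$$\|\chi D_j\|_{C^{-\alpha}}\lesssim(j+1)^2\vartheta^{j\alpha/(d+1)}.$$

Since $U_2\Subset\operatorname{int}Q$ can be taken as large as we like, Theorem 2.1(i) follows.

The density $\varphi h$ is $F_0$-invariant, and $v$ and $\bar v$ have the same integral against it. Telescoping gives

$$\langle d_\varepsilon,\varphi\rangle=\sum_{j<N}A_j-\varepsilon^{-1}\int\varphi\,g\,dx,\tag{7.6}$$

where

$$g(x)=\int\big(\bar v\circ F^N(x,y)-\bar v(x)\big)h_x(y)\,dy .$$

We show that the last term in (7.6) is negligible. Clearly $|g|\prec\varepsilon N$. Let $s=\varepsilon^{1/2}$ and $|x-x_*|\le s$. In the formula for $g(x)$, replace $h_x$ by $h_{x_*}$ and then $F$ by $\hat F_{x_*}$. By the continuity of $h_x$, and by (5.4) with $f=\bar v-\bar v(x)$, the error is $\prec\varepsilon^{6/5}$. Hence

$$(g*\eta_s)(x_*)=\int\big(\bar v_s(x_*+\varepsilon S_N)-\bar v_s(x_*)\big)\,d\mu_{x_*}+O(\varepsilon^{7/6}).$$

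The sum $S_N$ has mean zero and $|\nabla^2\bar v_s|\prec1/s$, so the integral is $\prec\varepsilon^{3/2}N^2$. Also $|\int\varphi\,(g-g*\eta_s)|\lesssim s\|\varphi\|_{C^1}\|g\|_\infty$. Therefore

$$\langle d_\varepsilon,\varphi\rangle=\sum_{j<N}A_j+O(\varepsilon^{1/6}\|\varphi\|_{C^1}).$$

By Lemma 7.3 and the choice of $\kappa$, $d_\varepsilon\to\sum_jD_j$ in the sense of distributions.

If $\varphi$ has scale $s$, the same lemma gives, for some $c'>0$,

$$|\langle d_\varepsilon,\varphi\rangle|\lesssim\log^3(2/s)+\varepsilon^{c'}s^{-d-1}.$$

When $s^{d+1}<\varepsilon^{c'}$ we use $|d_\varepsilon|\prec1$ instead. In both cases the bound is a power of $\log(2/s)$. So $d_\varepsilon$ is bounded in $C^{-1/4}_{\rm loc}(U_2)$. The same bound and the same distributional limit hold for $d_\varepsilon*\eta_r$. The embedding $C^{-1/4}\subset C^{-1/3}$ is compact for distributions with a fixed compact support, which finishes the proof. ∎

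## 8. Convergence of the recursion

*Proof of Theorem 2.1(ii).* By approximation in total variation, we may assume that the density of $y_0$ has bounded variation.

Let $\mathcal F_k$ be generated by the word of length $k$ followed by $(x_0,y_0)$ under $F_\varepsilon$. By Lemma 5.1, the conditional law of $(x_k,y_k)$ given $\mathcal F_k$ is a probability pair $(G,\rho)$ with $G\in\mathcal G(C_1\varepsilon)$. Put $x_k^*=G(0)$ and $Z_k=\|\rho\|_{BV}$. Then

$$|x_k-x_k^*|\le C_1\varepsilon,\qquad\sup_k\mathbf EZ_k\lesssim1 .$$

We apply Theorem 2.2 to the predicted positions

$$\hat x_k=\mathbf E(x_{k+N}|\mathcal F_k),\qquad z_l=\hat x_{lL},\qquad\mathcal H_l=\mathcal F_{lL},\qquad\Delta=\varepsilon^2L .$$

We always have $|\hat x_k-x_k|\lesssim\varepsilon N$. Moreover,

$$|\hat x_k-x_k|\prec\varepsilon\qquad\text{if }x_k\in U_2\text{ and }Z_k\le\varepsilon^{-10}.\tag{8.1}$$

Indeed, the first $2K$ increments contribute $O(\varepsilon K)$. After $K$ steps the conditional law is a family of bounded size. By Lemma 5.3 and (2.1), every increment after the first $2K$ therefore has conditional mean $\prec\varepsilon^2$.

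Choose $\chi\in C_c^\infty(U_2;[0,1])$ with $\chi=1$ on $U_1$. Put

$$D_\varepsilon=\chi\,(\bar a+d_\varepsilon*\eta_r),\qquad\tilde\Sigma=\chi\Sigma+(1-\chi)I,$$

and extend both periodically from a large cube. By Proposition 7.1, $D_\varepsilon\to\chi D$ in $C^{-1/3}$. Since $|d_\varepsilon|\prec1$, we have $\|D_\varepsilon\|_{C^\alpha}\prec r^{-\alpha}$ for $0<\alpha\le\frac12$. Fix $\alpha>0$ so small that $r^{-\alpha}\le L^{1/4}$.

Let $\tau$ be the first $l$ with $z_l\notin U_1$. We check (2.3)–(2.5) on the event $\{l<\tau\}$, writing $k=lL$. The event that $Z_k$ or $Z_{k+L}$ exceeds $\varepsilon^{-10}$ has probability $O(\varepsilon^{10})$. Since $|\xi_l|\lesssim\varepsilon N$, it is negligible in all three conditions.

*The mean.* By (2.1),

$$\mathbf E(\xi_l|\mathcal H_l)=\sum_{n=k}^{k+L-1}\mathbf E\big((\varepsilon b+\varepsilon^2a)(x_{n+N},y_{n+N})\,\big|\,\mathcal F_k\big)+o(\Delta).$$

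If $Z_k\le\varepsilon^{-10}$, then (8.1) gives $|x_n^*-z_l|\lesssim\varepsilon L$, which is less than $r$. Condition on $\mathcal F_n$, apply Proposition 6.1 at each $x$ with $|x-z_l|\le r$, and average against $\eta_r(z_l-x)$. This gives

$$\big|\varepsilon^{-1}\mathbf E\big(b(x_{n+N},y_{n+N})|\mathcal F_n\big)-(d_\varepsilon*\eta_r)(z_l)\big|\prec L^{-1/(2d)}Z_n .$$

By Lemma 5.3, the corresponding conditional mean of $a$ is $\bar a(z_l)+o(1)Z_n$. Since $\mathbf EZ_n\lesssim1$, condition (2.3) follows.

*The covariance.* Let $w=x_{k+L}-x_k^*$. Apply (5.4) with $x_*=x_k^*$, $n=L$ and $f=(x-x_*)^{\otimes2}$. It shows that replacing $F_\varepsilon$ by $\hat F_{x_*}$ changes $\mathbf E(w\otimes w|\mathcal F_k)$ by $O(\varepsilon^2Z_k)$. Under $\hat F_{x_*}$ we have $w=\varepsilon S_L+O(\varepsilon)$. So, by (5.2),

$$\mathbf E(w\otimes w|\mathcal F_k)=\varepsilon^2\big(L\Sigma(x_k^*)+O(L^{1/2}Z_k)\big).$$

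By (8.1), $|\xi_l-w|\prec\varepsilon$ outside the negligible event. The Cauchy–Schwarz inequality and the Hölder continuity of $\Sigma$ now show that the expectation in (2.4) is $\prec L^{-1/2}$. Condition (2.4) follows from the choice of $\alpha$.

*The higher moment.* By (8.1), $|\xi_l|\lesssim\varepsilon L$ outside the negligible event. The quantity in (2.5) is therefore

$$\prec r^{-1/2}(\varepsilon^2L)^{-1}(\varepsilon L)^{5/2}=L^{-1/2}.$$

For $l\ge\tau$, redefine the increments as

$$\xi_l=\Delta D_\varepsilon(z_l)+\Delta^{1/2}\tilde\Sigma^{1/2}(z_l)\,\varrho_l,$$

where the $\varrho_l$ are vectors of independent random signs, and enlarge the filtration accordingly. These increments also satisfy (2.3)–(2.5). By Theorem 2.2, the modified chain converges in law to the solution $X$ of (1.2) with coefficients $\chi D$ and $\tilde\Sigma$.

Consider the path that equals $X^\varepsilon(t)$ for $t\le\tau\Delta$, and $z_{\lfloor t/\Delta\rfloor}$ afterwards. It is uniformly within $O(\varepsilon N)$ of $z_{\lfloor t/\Delta\rfloor}$, so it also converges to $X$. For small $\varepsilon$, it agrees with $X^\varepsilon$ up to the exit time from $U$. Stopping at that time is almost surely continuous for $X$, by Section 4. Since $\chi=1$ near $\overline U$, the stopped limit is the one in the statement. ∎
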